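\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\End}{\mathcal End\,}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}

\title{The Minimal Dimension of the Hilbert Scheme of Space Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the smallest dimension of a component of the Hilbert scheme of smooth irreducible nondegenerate curves of degree $d$ and genus $g$ in $\PP^3$. We determine it up to an error $O(d)$, uniformly in $g$. In particular, components of the expected dimension $4d$ disappear when $g^2/d^3$ reaches $8/9$. Beyond this threshold we find the exact minimum for almost every genus up to $d^2/8$. The lower bounds come from deforming a Higgs bundle on $\PP^2$, and the matching components are built from determinantal surfaces.
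\end{abstract}

\tableofcontents

\section{Introduction}

We begin with what is known about the problem, and then state our results.

Let $\cH_{d,g}$ be the Hilbert scheme of smooth irreducible nondegenerate curves of degree $d$ and genus $g$ in $\PP^3$. When it is not empty, let $l_{d,g}$ be the smallest dimension of its components. Deformation theory gives $l_{d,g}\geq\chi(\cN_C)=4d$.

Chen \cite[Theorem 1.4]{Ch} improved this for $g^2\geq d^3$. Halphen's bound puts such a curve on a surface of degree at most an explicit number $\mu(d,g)$, and moving the curve on that surface gives
$$l_{d,g}\geq 4d+g-1-\mu(d,g)d.$$
If $g=\gamma d^{3/2}$ with $\gamma\geq1$ fixed, this bound is $(\sqrt{\gamma^2-1}+o(1))d^{3/2}$. One can also move the surface. For a surface of degree $s$, Kleppe's Hilbert-flag scheme has expected dimension
$$\lambda_s=4d+g-sd+\binom{s+3}{3}-2,$$
see \cite[Section 2.1]{K}. In the other direction, components of dimension $4d$ are known to exist asymptotically up to $\gamma=\frac{2\sqrt2}{3}$; see \cite{EH,F,W} and the discussion in \cite[Section 2]{Ch}. This leaves open both the location of the threshold, between $\frac{2\sqrt2}{3}$ and $1$, and the value of $l_{d,g}$ beyond it.

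Put $e=g-1+2d$ and $\rho=\sqrt{2d}$. For real $t>0$ define
$$u(t)=\frac dt-\frac t2,\qquad G(t)=\frac{d^2}{2t}+\frac{dt}{2}-\frac{t^3}{24},\qquad K(t)=dt-\frac{t^3}{6}.$$
We will often use the identities
\begin{equation}\label{id}
G'=-\tfrac12u^2,\qquad K'=tu,\qquad G-K=\tfrac12tu^2,\qquad \lambda_s=e-K(s)+2d+s^2+\tfrac{11}{6}s.
\end{equation}
The function $G$ is strictly decreasing, and $G(\rho)=\frac{2\sqrt2}{3}d^{3/2}$. If $e>G(\rho)$, let $\sigma\in(0,\rho)$ be the solution of $G(\sigma)=e$. Otherwise let $\sigma=\rho$. Set
$$\Phi(d,g)=G(\sigma)-K(\sigma)=\frac{(2d-\sigma^2)^2}{8\sigma}.$$

\begin{theorem}\label{main}
There is an absolute constant $c$ with the following properties.
\begin{enumerate}
\item If $0\leq g\leq\frac{2\sqrt2}{3}d^{3/2}-cd$, then $l_{d,g}=4d$.
\item Whenever $\cH_{d,g}$ is not empty, $|l_{d,g}-\Phi(d,g)|\leq cd$.
\end{enumerate}
\end{theorem}

Let us see what this says. Since $\rho-t\leq u(t)$ for $t\leq\rho$, we have $e-G(\rho)\leq u(\sigma)^3/2$. If $g\geq\frac{2\sqrt2}{3}d^{3/2}$, it follows that $u(\sigma)\geq d^{1/3}$, and so $\Phi$ is at least a constant times $d^{7/6}$. Thus \emph{for large $d$ and $g^2\geq\frac89d^3$, no component has dimension $4d$}. By part (1), the constant $\frac89$ is optimal.

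More generally, for fixed $\gamma>\frac{2\sqrt2}{3}$ and $g=\gamma d^{3/2}+O(1)$ we get
$$\frac{l_{d,g}}{d^{3/2}}\longrightarrow\frac{(2-x^2)^2}{8x},\qquad\text{where}\quad \frac1{2x}+\frac x2-\frac{x^3}{24}=\gamma,\quad 0<x<\sqrt2.$$
For example, at $\gamma=1$ the limit is $0.278\ldots$, while the bound of \cite{Ch} gives $0$.

For most genera above the threshold we can remove the error term.

\begin{theorem}\label{exact}
There is an absolute constant $c$ with the following property. Let $s$ be an integer with $4\leq s\leq\sqrt{2d}-1$, and suppose that
$$G(s+1)+c\,(d/s)^{3/2}\leq g-1+2d\leq G(s)-cs.$$
Then $\cH_{d,g}$ is not empty, and
$$l_{d,g}=4d+g-sd+\binom{s+3}{3}-2.$$
\end{theorem}

The interval $[G(s+1),G(s)]$ has length at least $u(s+1)^2/2$. Hence for any fixed $\gamma>\frac{2\sqrt2}{3}$, Theorem \ref{exact} applies to all but a proportion $O_\gamma(d^{-1/4})$ of the genera between $\gamma d^{3/2}$ and $d^2/8$. Above this range, Halphen's bound leads to the classical study of curves on cubics and quadrics.

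The main new step is Proposition \ref{key}. It shows that a curve whose minimal surface has degree larger than $\sigma$ has many more deformations than the Hilbert-flag scheme predicts. The constant $\frac{2\sqrt2}{3}$ also arises when the Bogomolov--Gieseker type inequality of \cite{M} is applied to $\cI_C$, and destabilizing sheaves supported on surfaces is the theme of \cite{FT}. These ideas guided our approach, but the proofs need only slope stability on $\PP^2$.

We work over $\mathbb C$. Constants implied by $O(\cdot)$ are absolute unless stated otherwise.

\section{Components of small dimension}

This section proves the upper bounds in both theorems. Below the threshold we attach lines to determinantal curves, following the method of \cite{S,HH}. Above it we construct curves of prescribed degree and genus on surfaces in Noether--Lefschetz components of maximal codimension.

\subsection{Determinantal curves and their secant lines}

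\begin{proof}[Proof of Theorem \ref{main}(1)]
Write $d_0\geq3$ as $\binom{n+1}{2}+r$ with $0\leq r\leq n$. By Gruson and Peskine \cite{GP}, there is a smooth connected projectively normal curve $C$ of degree $d_0$ with $h$-vector $(1,2,\dots,n,r)$. Its genus is
$$g_0(d_0)=\sum_{i=1}^{n-1}(i^2-1)+(n-1)r=\tfrac{2\sqrt2}{3}d_0^{3/2}+O(d_0),$$
and $g_0(d_0+1)-g_0(d_0)=n-1$. The generators of its ideal have degree at least $n$, and $H^2(\cI_C(a))=0$ for $a\geq n$. Applying $\operatorname{Hom}(-,\cI_C)$ to the free resolution, as in \cite[Section 2.1]{Ch}, gives $H^1(\cN_C)=\Ext^2(\cI_C,\cI_C)=0$.

If $H^1(\cN_C)=0$ and a line meets $C$ quasi-transversally in one or two points, then the union deforms to a smooth curve with $H^1(\cN)=0$ \cite[Theorem 4.1]{HH}. This replaces $(d,g)$ by $(d+1,g)$ or $(d+1,g+1)$.

Given $(d,g)$, take the largest $d_0$ with $g_0(d_0)\leq g$. If $c$ is large, then $d_0\leq d-\sqrt{2d}$, so $0\leq g-g_0(d_0)\leq d-d_0$. Attaching $d-d_0$ lines in turn, we reach a curve in $\cH_{d,g}$ with $h^0(\cN)=4d$.
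\end{proof}

\subsection{Curves on a determinantal surface}

Let $S\subset\PP^3$ be a smooth surface of degree $s\geq4$, with hyperplane class $H$. For a class $B$ put $q(B)=(B\cdot H)^2/s-B^2$. This depends only on the primitive part $B^0=B-\frac{B\cdot H}{s}H$. For a curve $C\subset S$, adjunction gives
\begin{equation}\label{adj}
G(s)-e=\tfrac12q(C)-\tfrac1{24}s^3.
\end{equation}
For a line bundle $B$, let
$$o_B:H^0(\cO_S(s))\to H^2(\cO_S)$$
be the obstruction to extending $B$ to a first order deformation of $S$. It is additive in $B$, and $o_H=0$.

\begin{lemma}\label{count}
Suppose that $B$ is $1$-regular, $o_B$ is surjective, and $n\geq4$. Then a general $C\in|B(n)|$ is smooth and irreducible, and $h^0(\cN_C)\leq\lambda_s$.
\end{lemma}

\begin{proof}
The bundle $B(n)$ is very ample and has no higher cohomology. Hence
$$h^0(\cN_{C/S})=\binom{s-1}{3}+g-1-(s-4)d.$$
Moreover $H^1(\cI_C(s))$ is dual to $H^1(B(n-4))=0$. So every section of $\cN_C$ comes from a first order deformation of the pair $(C,S)$. The image of $H^0(\cN_C)$ in $H^0(\cO_C(s))$ therefore has dimension at most $\dim\ker o_B=\binom{s+3}{3}-1-\binom{s-1}{3}$. The two numbers add up to $\lambda_s$.
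\end{proof}

\begin{lemma}\label{surface}
Let $s\geq4$ and $0\leq r<s$. Put $\nu_i=-1$ for $i\leq r$ and $\nu_i=0$ for $r<i\leq s$. There are a smooth surface $S$ of degree $s$, with a plane section consisting of distinct lines $\ell_1,\dots,\ell_s$, and a line bundle $M$ on $S$, such that:
\begin{enumerate}
\item $m_i:=M\cdot\ell_i=\nu_i+s-i$, and $q(M)=s^3/12+O(s)$;
\item for all integers $k_i\geq0$, the bundle $B=M+\sum k_i(H-\ell_i)$ is $1$-regular and $o_B$ is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
Use coordinates $x,y,z,w$. Let $\varphi=(\varphi_{ij})$ be general among the $s\times s$ matrices of forms in $x,y,z$, with $\deg\varphi_{ij}=\nu_i-\nu_j+1$, that are upper triangular modulo $z$. Define $M$ by
\begin{equation}\label{res}
0\to\bigoplus\cO_{\PP^3}(\nu_i-1)\xrightarrow{\ w-\varphi\ }\bigoplus\cO_{\PP^3}(\nu_i)\to M\to0,
\end{equation}
and let $S=\{\det(w-\varphi)=0\}$.

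At a point with $z\neq0$, the matrix $w-\varphi$ takes arbitrary values as $\varphi$ varies. Matrices of corank at least two have codimension four, so $S$ is smooth off $z=0$ by Bertini's theorem. The section $z=0$ is a nodal union of the lines $\ell_i=\{z=w-\varphi_{ii}=0\}$. Smoothness of $S$ at $\ell_i\cap\ell_j$, $i<j$, is an open condition. It holds if the only nonzero off-diagonal entries are $\varphi_{ij}$ and $\varphi_{ji}$, and both $\varphi_{ij}$ and $\varphi_{ji}/z$ are nonzero at that point. Thus $S$ is smooth and $M$ is a line bundle.

The triangular form filters $M|_{z=0}$ with graded pieces $\cO_{\ell_i}(\nu_i)$. The $i$th piece is $M|_{\ell_i}$ twisted down by the $s-i$ points of $\ell_i\cap(\ell_{i+1}\cup\dots\cup\ell_s)$. This gives $m_i$. By \eqref{res}, the minimum of the polynomial $\chi(M(n))$ over real $n$ is $O(s)$. By Riemann--Roch it equals $s^3/24-s/6-q(M)/2$. This proves (1).

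The bundle $M$ is $1$-regular by \eqref{res}. If $B$ is $1$-regular, the base point free pencil $|H-\ell_i|$ gives
$$0\to B(\ell_i-H)\to B^{\oplus2}\to B(H-\ell_i)\to0.$$
The group $H^2(B(\ell_i-H))$ is a quotient of $H^2(B(-H))=0$. It follows that $B(H-\ell_i)$ is $1$-regular too.

Finally, \eqref{res} gives $\Ext^1_{\PP^3}(M,M(-3))=0$, because $H^0(M(-1))=0$ and $H^1(M(n))=0$ for all $n$. By duality $\Ext^2_{\PP^3}(M,M(-1))=0$. So the differential $H^0(\cO_S(s-1))\to H^2(\cO_S(-1))$ in the local-to-global spectral sequence for $\Ext(M,M(-1))$ is surjective. The corresponding differential for $\Ext(M,M)$ is $\pm o_M$, and multiplication by $z$ maps $H^2(\cO_S(-1))$ onto $H^2(\cO_S)$. Hence $o_M$ is surjective on $zH^0(\cO_S(s-1))$. These deformations of $S$ keep every $\ell_i$, so each $o_{\ell_i}$ vanishes on them. Therefore $o_B$ is surjective.
\end{proof}

\begin{proposition}\label{exist}
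There is an absolute constant $c_1$ with the following property. Let $s\geq4$, $u=u(s)>0$ and $\delta=G(s)-e$. If
$$c_1s\leq\delta\leq\Bigl(\frac12+\frac s{100}\Bigr)u^2,$$
then $\cH_{d,g}$ has a component of dimension at most $\lambda_s$.
\end{proposition}

\begin{proof}
The hypothesis gives $u^2\geq7c_1$, so we may assume that $u$ is large. Since $d>s$, the curves below are nondegenerate. We first treat $s\geq s_1$, for a large absolute constant $s_1$.

Put $\kappa=\lfloor\sqrt{\delta/9s}\rfloor$ and $k=16\kappa+3$. Since $\delta\leq su^2/64$, we have $k\leq2u/3+3$. Choose $0\leq r<s$ and $n\in\mathbb Z$ with
$$d=\binom s2-r+ns+(s-1)k.$$
Then $n\geq u-k\geq4$. Take $S$ and $M$ from Lemma \ref{surface}. For any $k_i\geq0$ with sum $k$, Lemma \ref{count} applies to
$$C\in\Bigl|M+nH+\sum k_i(H-\ell_i)\Bigr|,$$
and $C$ has degree $d$. We must choose the $k_i$ to obtain the right genus. Using $\ell_i^2=2-s$ and $\ell_i\cdot\ell_j=1$, the right side of \eqref{adj} becomes
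\begin{equation}\label{value}
\frac{s-1}{2}\Bigl(\sum k_i^2-\frac{k^2}{s}\Bigr)+\sum k_i\Bigl(m_i-\frac{M\cdot H}{s}\Bigr)+O(s),
\end{equation}
where the error is independent of the $k_i$.

The sequence $\nu_i$ is constant on the first sixteen indices or on the last sixteen. Divide these indices into four consecutive blocks. On the $j$th block give $k_i$ the values
$$\kappa+a_j,\quad\kappa-a_j,\quad\kappa-a_j,\quad\kappa+a_j,\qquad 0\leq a_j\leq\kappa.$$
Their contribution to $\sum k_im_i$ does not depend on $a_j$. Put $k_i=1$ at three other indices $i_1,i_2,i_3$, and $k_i=0$ elsewhere. Then \eqref{value} equals
$$8s\kappa^2+2(s-1)\sum a_j^2+m_{i_1}+m_{i_2}+m_{i_3}+O(\kappa^2+s\kappa),$$
with an error independent of these choices.

By the four square theorem, $\sum a_j^2$ takes every value from $0$ to $\kappa^2$. The remaining $m_i$ include $s-17$ consecutive integers, so the sum of three of them covers $3s-59\geq2(s-1)$ consecutive integers. If $s_1$ and $c_1$ are large, we therefore obtain every element of $G(s)+\mathbb Z$ between $9s\kappa^2$ and $9s(\kappa+1)^2$. This includes $\delta$.

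Now fix one of the finitely many $s<s_1$. Here we use Green's argument for the density of Noether--Lefschetz loci \cite{CHM}, \cite[Section 5.3.4]{V}. Take $S$ and $M$ with $r=0$, put $\ell=\ell_1$, and write $|B|=\sqrt{q(B)}$. Since $H-\ell$ is nef and $|\ell|=(s-1)/\sqrt s$, the class $H-x\ell^0/|\ell|$ is ample for $0\leq x<\sqrt s$. So we can fix a large integer $N$ such that, with $\xi=M-N\ell$, the class $H+\frac34\sqrt s\,\xi^0/|\xi|$ is ample.

The surjective map $o_\xi$ is the differential of the $(0,2)$-part of $\xi^0$ as $S$ varies. By the implicit function theorem, every real primitive class $\zeta$ close to $\xi^0/|\xi|$ is of type $(1,1)$ on a surface $S'$ close to $S$. On $S'$ the corresponding map $o_\zeta$ is still surjective. Also $H+\frac34\sqrt s\,\zeta$ is K\"ahler on $S'$, since this is an open condition in families.

The orthogonal complement of $H,M,\ell$ in $H^2(S,\mathbb Z)$ is an even lattice. It has at least $2$ positive and $17$ negative squares, and its discriminant group has at most $3$ generators. An even indefinite lattice splits off a hyperbolic plane if its rank exceeds that number of generators by at least $3$ \cite[Corollary 1.13.5]{N}. So the complement contains two orthogonal hyperbolic planes.

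Put $q_0=2\delta+s^3/12$ and $b=\lfloor\sqrt{q_0}/|\xi|\rfloor$. Choose $C_0=b\xi+i\ell+nH$ with $0\leq i<s$ and $C_0\cdot H=d$. Then $q(C_0)-q_0$ is an even integer of size $O(\sqrt{q_0})$. It equals $v^2$ for a vector $v$ in the two hyperbolic planes with coordinates $O(q_0^{1/4})$. The class $C=C_0+v$ has degree $d$ and genus $g$, and $C^0/|C|$ is as close as we like to $\xi^0/|\xi|$ when $c_1$ is large. Thus $C$ is the class of a line bundle on some $S'$, with $o_C$ surjective.

Since $\delta\leq su^2/7$ and $d/s>u$ is large, we have $|C|\leq\frac34\sqrt s\,(d/s-s-1)$. Hence $C-(s+1)H$ is ample. By Kodaira vanishing $C-4H$ is $1$-regular, and Lemma \ref{count} applies.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems \ref{main}(2) and \ref{exact}]
In Theorem \ref{exact} we have $cs\leq G(s)-e\leq u(s)^2/2$, so Proposition \ref{exist} applies directly.

For Theorem \ref{main}(2), part (1) lets us assume $e\geq G(\rho)-c'd$, with $c'$ absolute. Projection from a general point gives $0\to\cO_C(1)\to\cN_C\to\omega_C(3)\to0$, so $l_{d,g}\leq4d+g$. This suffices when $\sigma$ is bounded, because then $\Phi=g+O(d)$. So assume that $\sigma$ is large.

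Fix a large constant $R$. Let $s$ be the largest integer at most $\sigma-1$ with $u:=u(s)\geq R\sqrt s$. Then $s$ is large. Note that
\begin{equation}\label{step}
u(s)-u(s+1)\leq\frac{u(s)}{s+1}+1.
\end{equation}
Hence $\delta=G(s)-e\geq u(s+1)^2/2\geq R^2s/8\geq c_1s$.

If $s>\sigma-2$, then $\sigma<\rho$, since $u(\rho-2)$ is bounded. In this case $\delta\leq u^2$ and $K(\sigma)-K(s)\leq2d$. Otherwise, maximality and \eqref{step} give $u\leq3R\sqrt s$. Then $d\leq s^2$ and $\sigma-s\leq u$, so
$$\delta\leq\tfrac12u^3+c'd\leq\tfrac1{100}su^2,\qquad K(\sigma)-K(s)\leq su^2=O(d).$$
In both cases Proposition \ref{exist} and \eqref{id} give $l_{d,g}\leq\lambda_s\leq\Phi+O(d)$.
\end{proof}

\section{Deformations of a curve and its minimal surface}

We now turn to the lower bounds. We first reduce the problem to deforming the ideal sheaf of the curve on a surface of minimal degree. Projecting to a plane turns this sheaf into a Higgs bundle. Its Harder--Narasimhan filtration yields a family of lower bounds, and a suitable average of them gives the result.

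\subsection{Curves on a surface in $\PP^3$}

Let $[C]\in\cH_{d,g}$, and let $S$ be a surface of minimal degree $s$ containing $C$. It is integral, but may be singular. Since $h^0(\cO_C(n))\leq nd+1$, we have $s^2\leq6d$. Restriction to a plane shows that $h^0(\cI_C(s))\leq\binom{s+2}{2}$.

The sheaf $Q=\cI_{C/S}$ is Cohen--Macaulay of rank one on $S$, and so is a stable sheaf on $\PP^3$. Let $D$ be the dimension of its moduli space at $[Q]$. We have $\chi(Q,Q)=-2s^2$ and $\Ext^3(Q,Q)=0$, so
\begin{equation}\label{Dmin}
D\geq2s^2+1.
\end{equation}
The following is a version of the Hilbert-flag count \cite{K} that keeps track of $D$.

\begin{lemma}\label{flag}
We have
$$\dim_{[C]}\cH_{d,g}\geq\lambda_s+(D-2s^2-1)-(h^0(\cI_C(s))-1).$$
In particular, $\dim_{[C]}\cH_{d,g}\geq e-K(s)+D-O(d)$.
\end{lemma}

\begin{proof}
Take a universal family $Q_b$ over a $D$-dimensional component of an \'etale neighborhood of $[Q]$. The group $\Ext^i(Q_b,\cO(-s))$ is dual to $H^{3-i}(Q_b(s-4))$. Near $[Q]$ it vanishes for $i\neq1,2$, because $H^0(Q(s-4))=0$. These groups are thus computed by a map of two vector bundles, whose ranks differ by
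$$\chi(Q(s-4))=\binom{s-1}{3}+4d-sd+g.$$
So the space of nonzero extensions of $Q_b$ by $\cO(-s)$, up to scalars, has dimension at least $D+\chi(Q(s-4))-1$ at the point given by $\cI_C$.

Nearby extensions are torsion free with trivial determinant, and hence are ideal sheaves of curves. The fiber of the resulting map over $[C]$ has dimension at most $h^0(\cI_C(s))-1$, since the map $\cO(-s)\to\cI_C$ determines the extension. We conclude using $\binom{s+3}{3}-\binom{s-1}{3}=2s^2+2$.
\end{proof}

\subsection{The Higgs bundle of a curve}

Choose coordinates with $(0:0:0:1)\notin S$, and let $\pi:S\to\PP^2$ be the projection from this point. Then $E=\pi_*Q$ is a vector bundle of rank $s$. Multiplication by the last coordinate is a map $\varphi:E\to E(1)$. As in the spectral correspondence \cite{BNR}, deforming $Q$ is the same as deforming the pair $(E,\varphi)$.

Put $\eta=e-G(s)$. Comparing the Hilbert polynomials of $E$ and $Q$ gives
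\begin{equation}\label{chern}
\mu(E)=\frac12-\frac s2-\frac ds,\qquad\ch_2(\End E)=2s\eta-\frac{s^2}{12}.
\end{equation}
Let $\mu_1\geq\dots\geq\mu_s$ be the Harder--Narasimhan slopes of $E$, repeated according to rank. Put $\mu_{ik}=\mu_i-\mu_k$ and $a=\mu_{1s}$.

Let $\mathbb K$ be the function field of $\PP^2$. Since $S$ is integral, $\mathbb K[\varphi]$ is a field of degree $s$, and the generic fiber of $E$ is one-dimensional over it. The map $\varphi$ sends $E^{\geq\mu}$ into $E^{\geq\mu-1}(1)$ and has no proper nonzero invariant subspace over $\mathbb K$. Therefore
\begin{equation}\label{gap}
\mu_i-\mu_{i+1}\leq1\quad\text{for all }i,\qquad\text{and so}\qquad a\leq s-1.
\end{equation}

\begin{proposition}\label{key}
There is a real number $L$ with $\max(1,a/2)\leq L\leq3s$ such that
$$D\geq\frac{2s\eta}{L}+\frac{s^2L^2}{6s+15L}+10^{-5}L^3-O(s^2).$$
\end{proposition}

The proof occupies this subsection and the next. We use two standard facts \cite[Chapter 3]{HL}. Tensor products of semistable sheaves are semistable modulo torsion. A semistable sheaf on $\PP^2$ satisfies Bogomolov's inequality $\ch_2\leq\rk\cdot\mu^2/2$.

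For an integer $j\geq0$, let $U_j\subset\End E$ be the Harder--Narasimhan piece with slopes greater than $j$. Let $\mathfrak p$ be the piece with slopes at least $0$. Thus $\mathfrak p$ consists of the endomorphisms preserving the filtration of $E$, and $U_j$ of those sending every $E^{\geq\mu}$ into $E^{>\mu+j}$. For $j\geq1$ put
$$n_j=\rk(U_{j-1}/U_j),\qquad\beta_j=\sum_{j-1<\mu_{ik}\leq j}\frac{\mu_{ik}^2}{2}-\ch_2(U_{j-1}/U_j).$$
Bogomolov's inequality gives $\beta_j\geq0$ and $\ch_2(\mathfrak p/U_0)\leq0$. The dual of the torsion free sheaf $\End E/\mathfrak p$ is $U_0$, so $\ch_2(\End E/\mathfrak p)\leq\ch_2(U_0)$. Hence $2\ch_2(U_0)\geq\ch_2(\End E)$, that is,
\begin{equation}\label{defect}
2\sum_{j\geq1}\beta_j\leq\sum_{\mu_{ik}>0}\mu_{ik}^2-\ch_2(\End E).
\end{equation}

We also need a well-known bound on sections; compare \cite{CHR}.

\begin{lemma}\label{sections}
If $F$ is torsion free on $\PP^2$ and $\mu_{\max}(F)\leq j$ for an integer $j\geq-1$, then $h^0(F)\leq\rk(F)\binom{j+2}{2}$.
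\end{lemma}

\begin{proof}
The case $j=-1$ is clear. For $j\geq0$, replace $F$ by the subsheaf generated by its sections. Its restriction to a general line is globally generated of slope at most $j$, and so has at most $(j+1)\rk F$ sections. Now apply induction to $F(-1)$.
\end{proof}

In the next lemma, $W_i$ denotes either $\mu_1-\mu_i$ for all $i$, or $\mu_i-\mu_s$ for all $i$.

\begin{lemma}\label{level}
Let $w_j$ be the number of indices $i$ with $W_i>j-1$. For every $j\geq1$,
$$D\geq\sum_{\mu_{ik}>j-1}\mu_{ik}+\frac{w_jj^2}{2}-\beta_j-3jn_j-\frac{3sj^2}{a+1}.$$
\end{lemma}

\begin{proof}
Passing to the dual pair if necessary, we may take $W_i=\mu_1-\mu_i$. Deformations of $(E,\varphi)$ are governed by the first of the complexes
$$\mathfrak g=\bigl[\End E\xrightarrow{[\varphi,\cdot]}\End E(1)\bigr],\qquad\mathfrak g_j=\bigl[U_j\xrightarrow{[\varphi,\cdot]}U_{j-1}(1)\bigr],$$
placed in degrees $0$ and $1$; see \cite{BR}. The second is a sheaf of differential graded Lie subalgebras of the first. Concretely, over an Artin ring with maximal ideal $\mathfrak m$, it governs deformations with gluing maps in $1+U_j\otimes\mathfrak m$ and local Higgs fields in $\varphi+U_{j-1}(1)\otimes\mathfrak m$.

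This deformation problem has a hull, with tangent space $\mathbb H^1(\mathfrak g_j)$ and obstructions in $\mathbb H^2(\mathfrak g_j)$. The slopes of $U_{j-1}$ are positive, so $H^2(U_{j-1}(1))=0$ and $\mathbb H^3(\mathfrak g_j)=0$. By Riemann--Roch, the hull has dimension at least
\begin{equation}\label{hull}
\chi(U_{j-1}(1))-\chi(U_j)\geq\deg U_{j-1}+\ch_2(U_{j-1}/U_j)\geq\deg U_{j-1}+\frac{n_j(j-1)^2}{2}-\beta_j.
\end{equation}

The hull maps to the deformation space of $Q$. The tangent space of its fiber over the origin is the kernel of $\mathbb H^1(\mathfrak g_j)\to\mathbb H^1(\mathfrak g)$. So this fiber has dimension at most $\dim\mathbb H^0(\mathfrak g/\mathfrak g_j)$. The slopes of $\End E/\mathfrak p$ are negative, so $\mathbb H^0(\mathfrak g/\mathfrak g_j)=H^0(\mathcal K)$, where
$$\mathcal K=\{\xi\in\mathfrak p:[\varphi,\xi]\in U_{j-1}(1)\}/U_j.$$
This sheaf is torsion free with $\mu_{\max}\leq j$. We bound its rank by working over $\mathbb K$.

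The kernel of $[\varphi,\cdot]$ on $\mathfrak p$ is $\mathfrak p\cap\mathbb K[\varphi]$. It is a field, say of degree $h$ over $\mathbb K$, and it acts on each graded piece of $E$. By \eqref{gap} there are at least $a+1$ pieces, so $h\leq s/(a+1)$.

The image of $[\varphi,\cdot]$ is orthogonal to $\mathbb K[\varphi]$ under the trace pairing. Fix a nonzero vector $v$ in the first piece of $E$. The endomorphisms $v\otimes\alpha$, where the linear form $\alpha$ vanishes on $E^{\geq\mu_1-j+1}$, form a subspace of $U_{j-1}$ of dimension $w_j$. No nonzero one is orthogonal to $\mathbb K[\varphi]$, because $\operatorname{tr}((v\otimes\alpha)f)=\alpha(fv)$ and $\mathbb K[\varphi]v$ is the whole generic fiber. Therefore
$$\rk\mathcal K\leq h+(\rk U_{j-1}-w_j)-\rk U_j=h+n_j-w_j.$$

By Lemma \ref{sections}, $D$ is at least the right side of \eqref{hull} minus $(h+n_j-w_j)\binom{j+2}{2}$. The result follows from $\binom{j+2}{2}-\frac{(j-1)^2}{2}\leq3j$ and $\frac{j^2}{2}\leq\binom{j+2}{2}\leq3j^2$.
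\end{proof}

Now let $\max(1,a/2)\leq L\leq3a$. For $0<y<L$, apply Lemma \ref{level} with $j=\lceil y\rceil$. Its first two terms are at least
$$\sum_{\mu_{ik}\geq y}\mu_{ik}+\frac{y^2}{2}\,\#\{i:W_i\geq y\}.$$
Multiply the inequality by $2(1-y/L)$ and integrate over $(0,L)$. Each $j$ receives weight at most $2$, so the last two terms contribute $O(Ls^2)$. For the first two terms, extending an integral past $y=L$ can only decrease it. Using \eqref{defect} and \eqref{chern}, we obtain
\begin{equation}\label{average}
LD\geq2s\eta+\sum_{\mu_{ik}>0}\Bigl(\mu_{ik}^2-\frac{\mu_{ik}^3}{L}\Bigr)+\sum_i\Bigl(\frac{W_i^3}{3}-\frac{W_i^4}{4L}\Bigr)-O(Ls^2).
\end{equation}

\subsection{Two numerical inequalities}

It remains to choose $L$. It is convenient to treat the slopes as the values of a random variable.

\begin{lemma}\label{moment}
Let $Y$ be a random variable of mean zero. Suppose its support is an interval $[y_0,1]\subset[-1,1]$, on which its law dominates $\varepsilon>0$ times Lebesgue measure. Let $Y'$ be an independent copy, and put $v=\EE Y^2$ and $W=1-Y$. Then for some $m\in[1,3]$,
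$$mv-\EE(Y-Y')_+^3+\frac\varepsilon{12}\EE(4mW^3-3W^4)\geq\frac{\varepsilon m^4}{6+15\varepsilon m}+\frac{\varepsilon^2}{90}.$$
\end{lemma}

\begin{proof}
Write $m=1+x$ with $0\leq x\leq2$. We have $\EE[(Y-Y')_+^2(1-YY')]=v+v^2$. Hence
\begin{align*}
v+v^2-\EE(Y-Y')_+^3&=\EE\bigl[(Y-Y')_+^2(1-Y)(1+Y')\bigr]\\
&\geq\varepsilon\,\EE\Bigl[(1+Y')\int_{Y'}^1(y-Y')^2(1-y)\,dy\Bigr]=\frac\varepsilon{12}\EE[W^4(2-W)].
\end{align*}
So the left side in the lemma is at least $v(x-v)+\frac\varepsilon{12}\EE p(W)$, where $p(W)=4mW^3-W^4-W^5$. Expanding at $1$ gives
$$p(1+z)=2+4x+p'(1)z+(16x-21)z^2+z^2\bigl[(10-4x)(1-z)+6(1-z^2)+1-z^3\bigr].$$
The last term is nonnegative on $[-1,1]$, and its integral over $[-1,0]$ is $\frac{107}{15}-\frac{7x}{3}$. Taking $z=-Y$, we get
$$\EE p(W)\geq2+4x+(16x-21)v+\varepsilon\Bigl(\frac73(3-x)+\frac2{15}\Bigr).$$
On the other side, Cauchy--Schwarz gives
$$\frac{\varepsilon m^4}{6+15\varepsilon m}\leq\frac{\varepsilon m^2}{6}+\frac{x^2m}{15}.$$
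It is therefore enough to find $x$ such that
$$P=\alpha-\frac{\beta\varepsilon}{12}+\frac7{36}(3-x)\varepsilon^2\geq0,$$
where
$$\alpha=v(x-v)-\frac{x^2(1+x)}{15},\qquad\beta=2x^2+(21-16x)v.$$
This holds whenever $\beta^2\leq112(3-x)\alpha$. Note that $P$ is concave in $v$, and that $0<v\leq1$.

For $v\leq\frac14$, take $x=4v$. Then $\alpha=v^2(29-16x)/15$ and $\beta=v(21-8x)$. The condition becomes $3129-3584x+832x^2\geq0$, which is true on $[0,1]$.

For $\frac14\leq v\leq\frac7{12}$, take $x=1$. The endpoint $v=\frac14$ was just treated. At $v=\frac7{12}$ we have $\alpha=\frac{79}{720}$ and $\beta=\frac{59}{12}$, so $\beta^2<24.2<224\alpha$.

For $\frac7{12}\leq v\leq1$, take $x=2$. At $v=\frac7{12}$ we have $\alpha=\frac{19}{720}$ and $\beta=\frac{19}{12}$, so $\beta^2<2.6<112\alpha$. At $v=1$ we have $\alpha>0>\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
If $a<2$, take $L=1$. Bogomolov's inequality gives $\ch_2(\End E)\leq2s^2$, and the claim follows from \eqref{chern}.

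Suppose $a\geq2$. Let $X$ be the piecewise linear function on $[0,s]$ with $X(0)=\mu_1$ and $X(i)=\mu_i$. View it as a random variable for the uniform probability measure. By \eqref{gap} it is $1$-Lipschitz, so its law dominates $1/s$ times Lebesgue measure on $[\mu_s,\mu_1]$.

Let $A\in[a/2,a]$ be the distance from $\EE X$ to the farther endpoint of this interval, and measure the $W_i$ from that endpoint. With the appropriate sign, $Y=\pm(X-\EE X)/A$ satisfies Lemma \ref{moment} with $\varepsilon=A/s$. Take $L=mA$.

Replacing $\mu_i$ by $X(y)$, for $i-1\leq y\leq i$, moves it by at most $1$. This changes the two sums in \eqref{average} by $O(Ls^2)$ in total. After this change, they add up to $s^2A^2/m$ times the left side in Lemma \ref{moment}. This is at least
$$\frac{s^2L^3}{6s+15L}+\frac{L^4}{90m^5}.$$
Since $90m^5<10^5$, dividing \eqref{average} by $L$ finishes the proof.
\end{proof}

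The second inequality shows that Proposition \ref{key} is strong enough, whatever the value of $L$.

\begin{lemma}\label{compare}
For $0<\sigma<s$ and $L>0$,
$$\frac{2s(G(\sigma)-G(s))}{L}+\frac{s^2L^2}{6s+15L}\geq K(s)-K(\sigma).$$
\end{lemma}

\begin{proof}
Put $\tau=s-\sigma$ and $y=d-s\sigma/2$. Then
\begin{equation}\label{diff}
G(\sigma)-G(s)=\tau\Bigl(\frac{y^2}{2s\sigma}+\frac{\tau^2}{24}\Bigr),\qquad K(s)-K(\sigma)=\tau\Bigl(y-\frac{\tau^2}{6}\Bigr).
\end{equation}
By homogeneity we may take $s=1$. After minimizing over $y$, it suffices to show that
$$\frac{L^2\tau(1-\tau)}{4}-\frac{(1+2L)\tau^3}{12}\leq\frac{L^3}{6+15L}.$$
With $\tau=Lx$ and $b=2+5L$, this reads
$$\frac x5(15+6x-x^2)\leq\frac4b+\frac{bx^2(3+2x)}{5}.$$
The right side is at least $\frac{4x}{5}\sqrt{15+10x}$. We may assume that $15+6x-x^2\geq0$, and then
$$16(15+10x)-(15+6x-x^2)^2=(x-1)^2(15+10x-x^2)\geq0.\qedhere$$
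\end{proof}

\subsection{The lower bounds}

Let $U$ be a component of $\cH_{d,g}$, and let $[C]\in U$ lie on no other component. From now on, $t$ denotes the minimal degree of a surface containing $C$. We apply the preceding results with $t$ in place of $s$. Recall that $t^2\leq6d$.

\begin{proof}[Proof of the lower bound in Theorem \ref{main}(2)]
We may assume that $e=G(\sigma)$ with $\sigma<\rho$, since otherwise $\Phi=0$. By Lemma \ref{flag},
$$\dim U\geq e-K(t)+D-O(d).$$
If $t\leq\sigma$, then $K(t)\leq K(\sigma)$ and $D\geq0$. If $t>\sigma$, then Proposition \ref{key} and Lemma \ref{compare} give $D\geq K(t)-K(\sigma)-O(d)$. In either case
$$\dim U\geq e-K(\sigma)-O(d)=\Phi-O(d).\qedhere$$
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{exact}]
Put $u=u(s)$. We have $s<\sigma<s+1$ and
$$u^2/2\geq G(s)-G(s+1)\geq c(d/s)^{3/2}.$$
Taking $c$ large, we may therefore assume that $d$ is large and $u\geq d^{3/8}$. The implied constants below do not depend on $c$. We must show that $\dim U\geq\lambda_s$.

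\emph{Case 1: $t\geq s+1$.} Put $N=K(t)-K(\sigma)$. We have $\lambda_s=e-K(\sigma)+O(d)$. So by Lemma \ref{flag}, it suffices to show that $D-N$ exceeds any prescribed multiple of $d$ once $c$ is large.

Here $\eta=G(\sigma)-G(t)\geq c(d/s)^{3/2}$. By \eqref{step}, $u_0:=u(\sigma)\geq u/2$. Put $\tau=t-\sigma$ and $y=d-t\sigma/2$, so that $\sigma u_0=y+\sigma\tau/2$. Then \eqref{diff} gives $\eta\geq\tau\sigma u_0^2/(12t)$. Concavity of $K$ gives $N\leq\tau\sigma u_0$. Hence $N\leq12t\eta/u_0$.

Take $L\leq3t$ from Proposition \ref{key}. If $L\leq u_0/12$, then $t\eta/L\geq N$, and
$$D-N\geq\frac{t\eta}{L}+\frac{tL^2}{51}-O(d)\geq\frac{t\eta^{2/3}}{51}-O(d)\geq\frac{c^{2/3}d}{51}-O(d).$$
If $L>u_0/12$, then Lemma \ref{compare} gives $D-N\geq10^{-5}L^3-O(d)$, and $L^3\geq d^{9/8}/24^3$. Either estimate is enough.

\emph{Case 2: $t\leq s$.} For $i<s$ we have $\lambda_i-\lambda_{i+1}=d-\binom{i+3}{2}\geq su/2$. Hence
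$$\lambda_t-\lambda_s\geq(s-t)su/2.$$
If $h^0(\cI_C(t))=1$, then Lemma \ref{flag} and \eqref{Dmin} give $\dim U\geq\lambda_t\geq\lambda_s$.

Suppose instead that $h^0(\cI_C(t))\geq2$. Then $d\leq t^2$ by B\'ezout's theorem, and Lemma \ref{flag} gives
$$\dim U\geq\lambda_s+(s-t)su/2+D-O(d).$$
Put $u_1=u(t)\geq u$. If $s+1-t>u_1/3000$, the second term is at least a constant times $su^2\geq d^{5/4}$, and we are done.

Otherwise, note that $H^0(E(t))\neq0$, so $\mu_1\geq-t$. By \eqref{chern} we get $a\geq u_1-\frac12$, and hence $L\geq u_1/3$. Also
$$\eta\geq G(s+1)-G(t)\geq-(s+1-t)u_1^2/2\geq-u_1^3/6000.$$
Proposition \ref{key} now gives
$$D\geq tu_1^2\Bigl(\frac1{459}-\frac1{1000}\Bigr)-O(d)\geq\frac{d^{5/4}}{1000}-O(d).$$
Again $\dim U\geq\lambda_s$.
\end{proof}

\begin{remark}
We have not made the constants explicit, so our theorems do not replace the explicit bound of \cite{Ch} for small $d$. We also do not know the exact value of $l_{d,g}$ near the threshold, or in the short intervals that Theorem \ref{exact} omits. For those genera Theorem \ref{main} determines it only up to $O(d)$.
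\end{remark}

\end{document}
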